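\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,ytableau}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\ytableausetup{centertableaux,boxsize=1.2em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Main Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
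\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\zm}{\zeta^{\mathfrak m}}
\newcommand{\sh}{\mathbin{\sqcup\mkern-3mu\sqcup}}
\newcommand{\dch}{\mathrm{dch}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gal}{Gal}

\title{A Schur basis of minimal depth for multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an explicit basis of the motivic multiple zeta values modulo $\zeta(2)$. It consists of Schur multiple zeta values of anti-hook shape, and an element of weight $w$ has at most $w/3$ boxes. The first main result says that the products of these values with $\zeta(2)^n/n!$ form a basis over $\Z_{(3)}$ of the span of all motivic multiple zeta values. This is a $3$-adic counterpart of the theorems of Brown and Hirose on Hoffman's basis, with the depth $w/2$ lowered to the bound predicted by Broadhurst and Kreimer. The second main result gives explicit polynomial generators, each of which is a single multiple zeta value of depth at most a third of its weight.
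\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Our aim is to find, among Schur multiple zeta values, a basis of all motivic multiple zeta values whose largest depth in each weight is as small as possible. An index $\bk=(k_1,\ldots,k_r)$ has weight $\wt(\bk)=k_1+\cdots+k_r$ and depth $\dep(\bk)=r$. For $k_r\geq2$ and $m\geq0$, consider
\begin{equation}\label{eq:def}
\zeta(\bk;m)=\sum_{\substack{0<n_1<\cdots<n_r\\ 0<l_1\leq\cdots\leq l_m\leq n_r}}
\frac{1}{n_1^{k_1}\cdots n_r^{k_r}\,l_1\cdots l_m}.
\end{equation}
The case $m=0$ is the multiple zeta value $\zeta(\bk)$. In general \eqref{eq:def} is a Schur multiple zeta value in the sense of Nakasuji, Phuksuwan and Yamasaki \cite{NPY}. Its shape is an anti-hook with $r+m$ boxes, and its weight is $\wt(\bk)+m$. For example,
\[
\zeta(6,5,2;2)=\zeta\left(\ \begin{ytableau}\none&\none&6\\ \none&\none&5\\ 1&1&2\end{ytableau}\ \right).
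\]

Integral--series identities were proved for anti-hooks by Kaneko and Yamamoto \cite{KY}, for diagonally constant indices on skew diagrams by Hirose, Murahara and Onozuka \cite{HMO}, and for their cyclic analogues by Fan, Lin and Yu \cite{FLY}. These identities express the series as integer combinations of multiple zeta values. As in \cite{FLY}, they also provide lifts to the algebra $\cH=\bigoplus_w\cH_w$ of motivic multiple zeta values. Behind the search for such identities lies the problem of reducing all values to an explicit and economical basis.

Brown \cite{Br1} proved Hoffman's conjecture \cite{Ho} that the $\zm(\bk)$ with all $k_i\in\{2,3\}$ form a basis of $\cH$. Hirose \cite{Hi} recently showed that the expansions in this basis have odd denominators. The depth of a Hoffman element of weight $w$ lies between $w/3$ and $w/2$. On the other hand, the conjecture of Broadhurst and Kreimer \cite{BK} (see also \cite{Br2}) predicts that depth at most $w/3$ suffices modulo $\zeta(2)$. Generators of small depth were found by computer in low weights by Bl\"umlein, Broadhurst and Vermaseren \cite{BBV}, who also conjectured their general form.

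To describe our basis, we call an index
\[
(a,c_1,\ldots,c_l,b),\qquad l\geq0,\quad a\in\{6,8,10\},\quad c_i\in\{3,5,9,11\},
\]
a \emph{bracket} if $b\in\{6,8\}$ and a \emph{terminal bracket} if $b=2$. Let $\cB$ be the set of all concatenations of copies of $(3)$, $(5)$, $(7)$ and brackets, followed by at most one terminal bracket. It includes the empty index, whose value is $1$. The decomposition of $\bk\in\cB$ is unique, since its even entries alternately open and close brackets. Put
\[
m(\bk)=\#\{i\mid k_i\in\{6,8,10\}\}+2\,\#\{i\mid k_i\in\{9,11\}\}+\#\{i\mid k_i=5\text{ inside a bracket}\},
\]
where the last term includes the terminal bracket. Let $L_w\subset\cH_w$ be the $\Z_{(3)}$-span of the motivic multiple zeta values of weight $w$. Our first main result is the following.

\begin{thmA}\label{thmA:basis}
The elements
\[
\frac{\zm(2)^n}{n!}\,\zm(\bk;m(\bk))\qquad(n\geq0,\ \bk\in\cB,\ 2n+\wt(\bk)+m(\bk)=w)
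\]
form a $\Z_{(3)}$-basis of $L_w$. In particular, the $\zm(\bk;m(\bk))$ with $\bk\in\cB$ form a basis of $\cH/\zm(2)\cH$. The number of boxes of each of them is at most a third of its weight.
\end{thmA}

For example, the basis modulo $\zm(2)$ in weight $12$ consists of
\[
\zm(5,7),\quad\zm(7,5),\quad\zm(3,3,3,3),\quad
\zm\left(\ \begin{ytableau}\none&3\\ \none&6\\ 1&2\end{ytableau}\ \right),\quad
\zm\left(\ \begin{ytableau}\none&6\\ \none&3\\ 1&2\end{ytableau}\ \right).
\]
Taking periods, every real multiple zeta value is a combination of the corresponding real numbers, with denominators prime to $3$. The resulting bound $(w+1)/3$ for the depth in $\cH_w$ is best possible (Corollary~\ref{cor:depth}). We do not prove the Broadhurst--Kreimer conjecture itself. Our basis does not split the depth filtration, as the absence of $\zm(9)$ shows.

The second main result gives algebra generators which are ordinary multiple zeta values. In Definition~\ref{def:generators} we attach an index to every aperiodic necklace in four letters of weights $3,5,6,7$, except for the single letter of weight $6$. Let $\cG$ be the set of these indices.

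\begin{thmA}\label{thmA:generators}
The algebra $\cH$ is the polynomial algebra over $\Q$ on $\zm(2)$ and the $\zm(\bk)$ with $\bk\in\cG$. Every $\bk\in\cG$ satisfies $\dep(\bk)\leq\wt(\bk)/3$.
\end{thmA}

The elements of $\cG$ of weight at most $13$ are
\begin{gather*}
(3),\ (5),\ (7),\ (3,5),\ (1,2,6),\ (3,7),\ (3,3,5),\ (1,2,8),\\
(5,7),\ (1,2,6,3),\ (3,3,7),\ (3,5,5),\ (1,2,10).
\end{gather*}

The proofs take place in characteristic $3$. Two elements of $\Gal(\overline\Q/\Q)$ give operators $\delta$ and $\sigma$ of weights $2$ and $3$ on the dual of $\bigoplus_wL_w/3L_w$. The operators $\sigma$, $[\delta,\sigma]$ and $[\delta,[\delta,\sigma]]$ have leading terms of depth one, while $\delta^3$ has a leading term of depth two, which is a Moore determinant. Each of the four has weight at least three times its depth. The central step is a triangularity property of their action (Theorem~\ref{thm:triangular}), from which the set $\cB$ is read off.

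Several ideas come from earlier work. Deligne \cite{De} used reduction modulo a prime together with the depth filtration to obtain bases at levels $2,3,4,6,8$. Two generators of weights $2$ and $3$ appear in characteristic $2$ in Willwacher's version \cite{Wi} of OpenAI's proof \cite{OA} of the Deligne--Drinfeld conjecture. Commutators with a lift of the cyclotomic character were used by Sharifi \cite{Sh} to construct Galois elements of higher weight. Lemma~\ref{lem:local} is a form of the linearized Ihara action of \cite{Br2}, and indices extended by strings of ones occur in \cite{BBV}.

Section~\ref{sec:background} collects the facts on motivic multiple zeta values that we need. The two operators are introduced in Section~\ref{sec:operators}, and the triangularity is proved in Section~\ref{sec:triangular}. Sections~\ref{sec:galois} and~\ref{sec:generators} contain the proofs of Main Theorems~\ref{thmA:basis} and~\ref{thmA:generators}. Section~\ref{sec:applications} gives applications to the depth and to cyclic Schur multiple zeta values.

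\section{Multiple zeta values}\label{sec:background}

In this section we fix notation for words and describe the dual of $L_w$.

We attach to $\bk$ the word $yx^{k_1-1}\cdots yx^{k_r-1}$, where $x$ and $y$ stand for $dt/t$ and $dt/(1-t)$, read from $0$ to $1$. The \emph{weight} of a word is its length, and its \emph{depth} is its degree in $y$. We write $\langle Z,v\rangle$ for the coefficient of a word $v$ in a series $Z$, and extend linearly in $v$. The shuffle product $\sh$ is dual to the coproduct for which $x$ and $y$ are primitive.

The shuffle algebra $\Q\langle x,y\rangle$ is the de Rham realization of the affine ring of the motivic path torsor of $\mathbb P^1\setminus\{0,1,\infty\}$ between the standard tangential base points at $0$ and $1$. This ring is an ind-object of the category of mixed Tate motives over $\Z$ \cite{DG}. Let $J$ be the de Rham realization of its largest subobject annihilated by the straight path $\dch$. Then $\cH=\Q\langle x,y\rangle/J$, and $\zm$ is the quotient map \cite[Section~2]{Br1}. We have $\zm(x)=\zm(y)=0$.

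\begin{theorem}[Brown \cite{Br1}]\label{thm:brown}
The graded algebra $\cH$ is isomorphic to the tensor product of $\Q[\zm(2)]$ with the shuffle algebra on one letter in each odd weight $\geq3$. In particular, $d_w=\dim\cH_w$ satisfies $\sum_wd_wT^w=1/(1-T^2-T^3)$.
\end{theorem}

Shuffle regularization has integer coefficients, so $\zm(v)\in L_w$ for every word $v$ of weight $w$. Let $vx$ be the word of an index $\bk$ with $k_r\geq2$. The integral--series identity \cite{KY} gives $\zeta(\bk;m)=\zeta((v\sh y^m)x)$, and we put $\zm(\bk;m)=\zm((v\sh y^m)x)$. This is a sum of motivic multiple zeta values of depth $r+m$. By \cite[Proposition~8]{IKZ},
\begin{equation}\label{eq:reg}
\zm(\bk;m)=(-1)^m\,\zm(yx^{k_1-1}\cdots yx^{k_r-1}y^m).
\end{equation}

Let $M_w$ be the module of all $Z\in\Z_3\langle x,y\rangle$ of weight $w$ with $\langle Z,J\rangle=0$. It is saturated of rank $d_w$, and $M_w=\operatorname{Hom}(L_w,\Z_3)$. Hence its image $\overline M_w$ in $\F_3\langle x,y\rangle$ is the dual space of $L_w/3L_w$. We use the notation $\langle\ ,\ \rangle$ for these pairings too.

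\section{Two operators in characteristic three}\label{sec:operators}

In this section we define $\delta$ and $\sigma$ and compute the leading terms of four operators built from them. Here and in Section~\ref{sec:triangular} the ground field is $\F_3$.

\subsection{The operators and their depth}

For $\psi\in\F_3\langle x,y\rangle$, let $D_\psi$ be the derivation with $D_\psi(x)=0$ and $D_\psi(y)=[\psi,y]$, and put
\[
S_\psi(v)=D_\psi(v)+v\psi.
\]
These are the usual Ihara operators. They satisfy $[S_\psi,S_\varphi]=S_{\{\psi,\varphi\}}$ with $\{\psi,\varphi\}=S_\psi(\varphi)-S_\varphi(\psi)$. Put $c_a=(-\ad x)^a(y)$. Let $\delta_0$ be the derivation $x\mapsto x^3$, $y\mapsto0$, and let $\delta_2$ be the derivation $x\mapsto0$, $y\mapsto y^3$. Fix $\varepsilon\in\F_3^\times$ and $\varepsilon'\in\F_3$, and define
\begin{equation}\label{eq:operators}
\delta=\delta_0+\varepsilon S_{c_1}+\delta_2,\qquad \sigma=S_{c_2+\varepsilon'[y,c_1]}.
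\end{equation}

Let $U$ be the free associative algebra on two symbols $\delta,\sigma$ of weights $2,3$. It acts on $\F_3\langle x,y\rangle$ by \eqref{eq:operators}. We make $\delta$ and $\sigma$ primitive. Since $x^3$ and $y^3$ are primitive, both operators are coderivations. Therefore $u\mapsto u\cdot1$ is a morphism of coalgebras. In $U$ we put
\[
\sigma_3=\sigma,\qquad\sigma_5=-[\delta,\sigma_3],\qquad\sigma_7=[\delta,\sigma_5],\qquad\gamma=-\delta^3.
\]
Let $V$ be the subalgebra generated by these four elements, and $U'$ the Hopf subalgebra generated by all $(\ad\delta)^i\sigma$. Since $(\ad\delta)^3=\ad(\delta^3)$, the latter generators are, up to sign, the $(\ad\gamma)^j\sigma_k$ with $j\geq0$ and $k\in\{3,5,7\}$. By Lazard elimination \cite{Re}, $U'$ and $V$ are free on their respective generators, and
\begin{equation}\label{eq:lazard}
U=\bigoplus_{i\geq0}U'\delta^i,\qquad V=\bigoplus_{j\geq0}U'\gamma^j=U'\oplus V\gamma.
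\end{equation}

We represent $x^{a_0}yx^{a_1}\cdots yx^{a_l}$ by the monomial $t_0^{a_0}\cdots t_l^{a_l}$. Then $c_a=(t_1-t_0)^a$. Let $\vartheta$ be the element of depth two given by
\begin{equation}\label{eq:moore}
\vartheta=\det\begin{pmatrix}1&t_0&t_0^3\\1&t_1&t_1^3\\1&t_2&t_2^3\end{pmatrix}
=(t_1t_2^3-t_1^3t_2)+t_0(t_1^3-t_2^3)+t_0^3(t_2-t_1).
\end{equation}

\begin{lemma}\label{lem:leading}
For $k\in\{3,5,7\}$, the operator $\sigma_k-S_{c_{k-1}}$ raises the depth by at least $2$. The operator $\gamma-S_\vartheta$ raises it by at least $3$.
\end{lemma}
\begin{proof}
The three summands of $\delta$ raise the depth by $0$, $1$ and $2$. We have $[\delta_0,S_\psi]=S_{\delta_0(\psi)}$. On polynomials, $\delta_0$ acts as $\sum_it_i^3\,\partial/\partial t_i$, so $\delta_0(c_a)=ac_{a+2}$. This gives the first assertion.

For the second, we expand $\delta^3$ using $A^2B+ABA+BA^2=[A,[A,B]]$. The part of depth $0$ is the derivation $\delta_0^3$, which vanishes because $\delta_0(x^3)=0$. The part of depth $1$ is $\varepsilon[\delta_0,[\delta_0,S_{c_1}]]$, which vanishes because $\delta_0(c_3)=0$. Since $\delta_0$ commutes with $\delta_2$, the part of depth $2$ is $[S_{c_1},[S_{c_1},\delta_0]]=-S_{\{c_1,c_3\}}$. With $u_i=t_i-t_{i-1}$, the definition of $S$ gives
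\[
S_{c_a}(c_b)=(u_1+u_2)^b(u_1^a-u_2^a)+u_1^bu_2^a.
\]
Hence $\{c_1,c_3\}=u_1u_2^3-u_1^3u_2=\vartheta$.
\end{proof}

All our operators preserve $x\F_3\langle x,y\rangle$. We identify the quotient with the tensor algebra of $\F_3[t]$ by writing $[t^{n_1}|\cdots|t^{n_r}]$ for $yx^{n_1}\cdots yx^{n_r}$. The $t^{n_i}$ are called the \emph{entries} of this word.

\begin{lemma}\label{lem:local}
Let $\psi=\sum_kt_0^k\psi_k(t_1,\ldots,t_l)$ be invariant under cyclic permutations of $t_0,\ldots,t_l$. Then
\begin{multline}\label{eq:local}
S_\psi[\phi_1|\cdots|\phi_r]=[\phi_1|\cdots|\phi_r|\psi_0]\\
+\sum_{i=1}^r\sum_{k\geq1}\bigl([\cdots|\phi_{i-1}|t^k\phi_i|\psi_k|\phi_{i+1}|\cdots]-[\cdots|\phi_{i-1}|\psi_k|t^k\phi_i|\phi_{i+1}|\cdots]\bigr),
\end{multline}
where each $\psi_k$ occupies $l$ entries.
\end{lemma}
\begin{proof}
For a word $v$ beginning with $y$, the element $S_\psi(v)$ is $\psi v$ plus the sum over $i$ of the terms obtained by replacing $yx^{n_i}$ with $yx^{n_i}\psi-y\psi x^{n_i}$. By cyclic invariance, this difference is $\sum_{k\geq0}([t^k\phi_i|\psi_k]-[\psi_k|t^k\phi_i])$. The terms with $k=0$, together with $\psi v\equiv[\psi_0|\phi_1|\cdots|\phi_r]$, telescope to the first term of \eqref{eq:local}.
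\end{proof}

The lemma applies to $c_2$, $c_4$, $c_6$ and $\vartheta$.

\subsection{The digit degree}

Put $p=t$ and $q=t^3$. Each power of $t$ is uniquely of the form $p^aq^b$ with $0\leq a\leq2$, and we call $a+b$ its \emph{degree}. The degree of a word is the sum of the degrees of its entries. This defines an increasing filtration of $\F_3[t]$ with associated graded ring
\[
R=\F_3[p,q]/(p^3).
\]
We identify the monomials of $R$ with the powers of $t$. Put
\[
f_3=p^2,\qquad f_5=pq,\qquad f_7=q^2.
\]
Then $c_{k-1}=f_k(p_1-p_0,q_1-q_0)$, where $p_i=t_i$ and $q_i=t_i^3$. Thus $c_2,c_4,c_6$ and $\vartheta$ are homogeneous of degree $2$, and their operators raise the degree by at most $2$. The parts which raise it by exactly $2$ are given by \eqref{eq:local} with the products $t^k\phi_i$ computed in $R$. We denote them by $\bar\sigma_3,\bar\sigma_5,\bar\sigma_7,\bar\gamma$. They define an action $u\mapsto\bar u$ of $V$ on the tensor algebra $T(R)$.

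We give a monomial of $V$ the \emph{type} $(s,j)$ if it has $s$ letters $\sigma_k$ and $j$ letters $\gamma$. Types are ordered first by $s+2j$ and then by $j$. For $0\neq u\in V$, let $u^\sharp$ be its nonzero component of smallest type. If $u\in U'$, then $u^\sharp\in U'$.

\begin{lemma}\label{lem:compare}
Let $u^\sharp$ have type $(s,j)$, and let $v$ be a word in $T(R)$ of depth $s+2j$ and degree $2(s+j)$. Then $\langle u\cdot1,v\rangle=\langle\overline{u^\sharp}\cdot1,v\rangle$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:leading}, a monomial of type $(s',j')$ sends $1$ to an element of depth at least $s'+2j'$. The part of exactly this depth has degree at most $2(s'+j')$, and its top part is given by the barred operators. If $(s',j')$ is larger than $(s,j)$, then either $s'+2j'>s+2j$, or these numbers agree and $s'+j'<s+j$. In both cases the monomial does not contribute.
\end{proof}

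\section{A triangularity theorem}\label{sec:triangular}

In this section we show that the words in \eqref{eq:reg} with $\bk\in\cB$ and $m=m(\bk)$ separate the elements of $U'\cdot1$. We then deduce that $U$ acts freely on $1$.

\subsection{Three moves}

Call a word in $T(R)$ \emph{negligible} if some entry of degree at most $1$ has an entry of positive degree somewhere to its right. For monomials $\phi_i\in R$ with $\deg\phi_i\geq2$ for $i<r$ and $\deg\phi_r\geq1$, we write
\[
(\phi_1,\ldots,\phi_r;m)=[\phi_1|\cdots|\phi_r|\underbrace{1|\cdots|1}_{m}].
\]
These are the words of positive degree which are not negligible.

\begin{lemma}\label{lem:moves}
The span of the negligible words is stable under the four barred operators. Modulo this span, we have $\bar\sigma_k\cdot1=(f_k;0)$, $\bar\gamma\cdot1=0$ and
\begin{align}
\bar\sigma_k(\ldots,\phi;m)&=\mathbf 1_{\{\deg\phi\geq2\}}(\ldots,\phi,f_k;m)+(\ldots,\phi f_k;m+1)
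-\sum_{z\in\{p,q\}}\Bigl(\ldots,\phi\frac{\partial f_k}{\partial z},z;m\Bigr),\label{eq:move-sigma}\\
\bar\gamma(\ldots,\phi;m)&=(\ldots,\phi p,q;m+1)-(\ldots,\phi q,p;m+1).\label{eq:move-gamma}
\end{align}
\end{lemma}
\begin{proof}
For $\bar\sigma_k$, the $i$-th summand in \eqref{eq:local} replaces the entry $\phi=\phi_i$ with
\[
[\phi f_k|1]-[1|\phi f_k]-\sum_{z\in\{p,q\}}\bigl([\phi\,\partial_zf_k|z]-[z|\phi\,\partial_zf_k]\bigr).
\]
For $\bar\gamma$, by \eqref{eq:moore}, it replaces $\phi$ with
\[
[\phi p|q|1]-[\phi p|1|q]+[\phi q|1|p]-[\phi q|p|1]-[q|1|\phi p]+[1|q|\phi p]-[1|p|\phi q]+[p|1|\phi q].
\]
Each of these strings contains an entry of degree at most $1$ and an entry of positive degree. This proves stability.

Now apply \eqref{eq:local} to $(\phi_1,\ldots,\phi_r;m)$. The summands with $i<r$ are negligible. The summand with $i=r$ gives \eqref{eq:move-gamma} and the last two terms of \eqref{eq:move-sigma}. For $\phi=1$, both replacements above simplify to $[\psi_0|1]-[1|\psi_0]$, where $\psi_0=[f_k]$ or $\psi_0=[p|q]-[q|p]$, respectively. Hence the remaining summands and the first term of \eqref{eq:local} telescope to $[\phi_1|\cdots|\phi_r|\psi_0|1|\cdots|1]$. This is negligible unless $\psi_0=[f_k]$ and $\deg\phi_r\geq2$. Finally, the image of the empty word is $\psi_0$.
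\end{proof}

We call the first term of \eqref{eq:move-sigma} a \emph{push}, and use the same name for $1\mapsto(f_k;0)$. The second term is a \emph{raise}. All other terms are \emph{splits}. A split replaces the last entry $\phi$ of positive degree with two entries $\phi\ell,z$. The possible pairs $(\ell,z)$ are
\begin{equation}\label{eq:splits}
\begin{array}{c|c|c|c}
\sigma_3&\gamma&\sigma_5&\sigma_7\\\hline
(p,p)&(p,q),\ (q,p)&(p,q),\ (q,p)&(q,q)
\end{array}.
\end{equation}
Every move has coefficient $\pm1$. For a given letter, $\ell$ determines the split.

A \emph{sequence} is a tuple $\bw=(w_1,\ldots,w_n)$ of letters $\sigma_3,\gamma,\sigma_5,\sigma_7$. It stands for the monomial $w_n\cdots w_1\in V$, so that $w_1$ acts first. It is \emph{regular} if it does not begin with $\gamma$. A \emph{history} of $\bw$ is a choice of one move for each successive letter, starting from the empty word, with nonzero result. Only regular sequences have histories. We order sequences of the same length lexicographically, with
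\begin{equation}\label{eq:order}
\sigma_3<\gamma<\sigma_5<\sigma_7.
\end{equation}

\begin{lemma}\label{lem:kinds}
The result of a history determines which of its steps are pushes, raises and splits.
\end{lemma}
\begin{proof}
An entry is created with degree $2$ by a push or with degree $1$ by a split. Each subsequent raise adds $2$ to its degree. The creation of the next entry adds $0$ if it is a push and $1$ if it is a split, and afterwards the entry does not change. Thus its initial and final degrees determine the number of raises and, by parity, the way the next entry is created. The first entry is created by a push, and we proceed from left to right.
\end{proof}

\begin{definition}\label{def:standard}
The \emph{standard history} of a regular sequence $\bw$ is given by the following rules.
\begin{enumerate}[(i)]
\item The letter $\gamma$ acts by the split $(q,p)$.
\item If the last entry of positive degree is $p$, then $\sigma_3$ acts by its split, and $\sigma_5$ and $\sigma_7$ act by raises.
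\item In all other cases, $\sigma_k$ acts by a push.
\end{enumerate}
We denote the resulting word by $\pi(\bw)$.
\end{definition}

\begin{lemma}\label{lem:bijection}
The map $\pi$ is a bijection from the regular sequences to the words
\[
yx^{k_1-1}\cdots yx^{k_r-1}y^{m(\bk)}\qquad(\bk\in\cB).
\]
If $\bw$ has type $(s,j)$, then $\pi(\bw)$ has depth $s+2j$, degree $2(s+j)$ and weight at least $3(s+2j)$.
\end{lemma}
\begin{proof}
An entry $t^{k-1}$ corresponds to the component $k$ of an index. An entry created by a push of $\sigma_k$ ends as $f_kq$ if the next letter is $\gamma$, and as $f_k$ otherwise. This gives the components $6,8,10$ and $3,5,7$. In the first case $m$ increases by $1$ and the next entry is created as $p$. For an entry created as $p$, the possibilities are
\[
\begin{array}{l|cccc|ccc}
\text{letters acting on it}&\sigma_3&\gamma&\sigma_5,\gamma&\sigma_7,\gamma&\sigma_5&\sigma_7&\text{none}\\\hline
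\text{final entry}&p^2&pq&p^2q^2&pq^3&p^2q&pq^2&p\\
\text{component}&3&5&9&11&6&8&2\\
\text{increase of }m&0&1&2&2&1&1&0
\end{array}.
\]
In the first four cases the next entry is again created as $p$. In the next two it is created by a push, if it exists. In the last case the sequence has ended. None of these entries vanishes in $R$, and we obtain exactly the descriptions of $\cB$ and $m(\bk)$. The last assertion holds because each $\sigma_k$ adds depth $1$ and weight $k$, each $\gamma$ adds depth $2$ and weight $6$, and each letter adds degree $2$.
\end{proof}

\begin{theorem}\label{thm:triangular}
Let $\bw$ and $\bw'$ be sequences of the same length, with $\bw$ regular. Then
\[
\langle\overline{\bw'}\cdot1,\pi(\bw)\rangle=
\begin{cases}\pm1&\text{if }\bw'=\bw,\\0&\text{if }\bw'<\bw\text{ or }\bw'\text{ is not regular}.\end{cases}
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:moves}, the coefficient is a signed count of the histories of $\bw'$ with result $\pi(\bw)$. Take such a history, and suppose that its letters and moves agree with the standard history of $\bw$ before step $i$. It suffices to show that $w'_i\geq w_i$, and that the two moves at step $i$ agree if $w'_i=w_i$. By Lemma~\ref{lem:kinds}, the two histories make the same kind of move at every step.

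Suppose that step $i$ is a split. It gives the current entry its final value, so the multiplier $\ell$ is the same in both histories. Hence equal letters make equal moves. If $w_i=\sigma_3$, the inequality is trivial. If $w_i=\gamma$, then $\ell=q$, and \eqref{eq:splits} gives $w'_i\neq\sigma_3$.

Suppose that step $i$ is a push or a raise, with $w_i=\sigma_k$ and $w'_i=\sigma_{k'}$. After this step the current entries are $\phi f_k$ and $\phi f_{k'}$ with the same $\phi\in\{1,p\}$. The next step is not a raise, by Definition~\ref{def:standard}. If it is a push, or if there is no next step, then $\phi f_k=\phi f_{k'}$ and $k'=k$. If it is a split, then $w_{i+1}=\gamma$, and
\[
\phi f_k\,q=\phi f_{k'}\,\ell\neq0\qquad\text{for some }\ell\in\{p,q\}.
\]
Comparing the exponents of $q$ gives $k'\geq k$. For $k'=k$ the moves at step $i$ agree.
\end{proof}

\begin{example}
There are two regular sequences of type $(2,1)$ and weight $12$. Since $p^3=0$, each has only one history:
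\begin{align*}
(\sigma_3,\sigma_3,\gamma)&\colon\quad(p^2;0)\longmapsto(p^2,p^2;0)\longmapsto-(p^2,p^2q,p;1),\\
(\sigma_3,\gamma,\sigma_3)&\colon\quad(p^2;0)\longmapsto-(p^2q,p;1)\longmapsto-(p^2q,p^2,p;1).
\end{align*}
They give the anti-hooks $\zm(3,6,2;1)$ and $\zm(6,3,2;1)$ of the introduction.
\end{example}

\subsection{Freeness of the action}

\begin{corollary}\label{cor:perfect}
In each weight, the linear forms $u\mapsto\langle u\cdot1,\pi(\bw)\rangle$ with $\bw$ regular form a basis of the dual of $U'$.
\end{corollary}
\begin{proof}
By \eqref{eq:lazard}, their number is the dimension of $U'$ in that weight. Let $u\in U'$ be nonzero. Then $u^\sharp\notin V\gamma$, so $u^\sharp$ contains a regular sequence. If $\bw$ is the largest one, Lemma~\ref{lem:compare} and Theorem~\ref{thm:triangular} give $\langle u\cdot1,\pi(\bw)\rangle\neq0$.
\end{proof}

\begin{lemma}\label{lem:primitive}
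A homogeneous primitive element of $U$ has the form $u_0+c\delta^n$ with $u_0\in U'$ primitive and $c\in\F_3$. If $c\neq0$, then $n=1$ or $3\mid n$.
\end{lemma}
\begin{proof}
Let $\pr\colon U\to\F_3[\delta]$ be the Hopf algebra map which fixes $\delta$ and kills $\sigma$. If $u$ is primitive, so is $\pr(u)=c\delta^n$. This gives the condition on $n$. The element $u-c\delta^n=\sum_iu_i\delta^i$, with $u_i\in U'$, is primitive and is killed by $\pr$. Applying $\mathrm{id}\otimes\pr$ to its coproduct gives
\[
\sum_i(u_i\otimes1)(\delta\otimes1+1\otimes\delta)^i=\sum_iu_i\delta^i\otimes1.
\]
Hence $u_i=0$ for $i\geq1$.
\end{proof}

\begin{proposition}\label{prop:free}
The map $U\to\F_3\langle x,y\rangle$, $u\mapsto u\cdot1$, is injective.
\end{proposition}
\begin{proof}
This is a morphism of connected graded coalgebras. Thus a nonzero element $u$ of least weight in its kernel would be primitive. Since $\delta\cdot1=\varepsilon c_1\neq0$, Lemma~\ref{lem:primitive} gives $u=u_0+c\gamma^j$ with $u_0\in U'$. Either $u^\sharp\in U'$, or $u^\sharp=c\gamma^j$. In the first case, the proof of Corollary~\ref{cor:perfect} gives $u\cdot1\neq0$. In the second case, work modulo the words containing an entry $1$. Every replacement for $\bar\gamma$ in the proof of Lemma~\ref{lem:moves} contains such an entry, so $\bar\gamma^j\cdot1\equiv([p|q]-[q|p])^{\otimes j}\neq0$. Again $u\cdot1\neq0$ by Lemma~\ref{lem:compare}.
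\end{proof}

\section{The Galois action and the basis theorem}\label{sec:galois}

In this section we identify $U\cdot1$ with the dual of the multiple zeta values modulo $3$, and prove Main Theorem~\ref{thmA:basis}.

\subsection{Two Galois elements}

We compose paths from left to right. Let $F$ be the pro-$3$ fundamental group at the tangential base point $0$. It is free on the positive loop $X$ around $0$ and the positive loop $Y$ around $1$, the latter transported along $\dch$. We identify $\Z_3[[F]]$ with $\Z_3\langle\langle x,y\rangle\rangle$ by $X=1+x$ and $Y=1-y$. An element $g\in\Gal(\overline\Q/\Q)$ acts by
\[
g(\dch)=\Phi_g\,\dch,\qquad g(X)=X^{\chi(g)},\qquad g(Y)=\Phi_gY^{\chi(g)}\Phi_g^{-1},
\]
where $\chi$ is the cyclotomic character and $\Phi_g$ lies in the closed commutator subgroup of $F$. We use the following two classical formulas (see \cite{Ih,IKY}).
\begin{enumerate}[(G1)]
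\item The part of weight $2$ of $\Phi_g$ is $\pm\frac{1}{24}(\chi(g)^2-1)[y,x]$, with a sign independent of $g$.
\item If $\chi(g)=1$, then the coefficient of $yx^2$ in $\Phi_g$ is a $3$-adic unit times the value at $g$ of the Soul\'e character of weight $3$.
\end{enumerate}
Modulo $3$, this character is the Kummer character of $(1-\rho)(1-\rho^2)^4=3(1-\rho^2)^3$, where $\rho$ is a primitive cube root of unity. It is nonzero, because $\sqrt[3]{3}$ lies in no abelian extension of $\Q$. Hence we can fix $g$ and $h$ with
\[
\chi(g)=4,\qquad\chi(h)=1,\qquad\langle\Phi_h,yx^2\rangle\equiv1\pmod3.
\]

We let the Galois group act on $\Z_3\langle\langle x,y\rangle\rangle$ through the identification $v\mapsto v\,\dch$. Let $A$ and $B$ be the operators $g-1$ and $h-1$. Modulo $3$ we have $X^4=1+x+x^3+x^4$ and $Y^4=1-y-y^3+y^4$. By (G1), $\Phi_g\equiv1+\varepsilon c_1+\cdots$ with $\varepsilon\neq0$, since $15/24$ is a unit. Also $\Phi_h=1+\psi_h+\cdots$, where $\psi_h$ is a Lie polynomial of weight $3$ with $\psi_h\equiv c_2+\varepsilon'[y,c_1]$. Therefore, for these $\varepsilon$ and $\varepsilon'$,
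\begin{equation}\label{eq:AB}
A\equiv\delta+(\text{weight}\geq3),\qquad B\equiv\sigma+(\text{weight}\geq4)\pmod3.
\end{equation}

Let $W\subset\Q_3\langle\langle x,y\rangle\rangle$ be the $\Q_3$-span of all the series $\Phi_{g'}$ with $g'\in\Gal(\overline\Q/\Q)$. It contains $1$ and is stable under $A$ and $B$.

\begin{lemma}\label{lem:W}
If $e\in W$ has no terms of weight less than $w$, then its part of weight $w$ lies in $M_w\otimes\Q_3$.
\end{lemma}
\begin{proof}
Let $J^B$ be the Betti realization of the subobject which defines $J$. It annihilates $\dch$, and $J^B\otimes\Q_3$ is stable under the Galois group, being the $3$-adic realization of that subobject \cite{DG}. Hence $J^B$ annihilates $W\dch$.

Let $I$ be the augmentation ideal. For $v\in J$ of weight $w$, the iterated integral of $v$ lies in $J^B\otimes\mathbb C$. It vanishes on $I^{w+1}\dch$, and on $I^w/I^{w+1}$ it equals $(2\pi i)^w\langle\,\cdot\,,v\rangle$. Since $I$ and $\langle\,\cdot\,,v\rangle$ are defined over $\Q$, some element of $J^B$ vanishes on $I^{w+1}\dch$ and induces $\langle\,\cdot\,,v\rangle$ on $I^w/I^{w+1}$. Evaluating it on $e\,\dch$ gives $\langle e,v\rangle=0$.
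\end{proof}

\begin{proposition}\label{prop:lattice}
\leavevmode
\begin{enumerate}[(i)]
\item The map $u\mapsto u\cdot1$ is an isomorphism from the part of weight $w$ of $U$ onto $\overline M_w$.
\item The element $\varpi_n=\zm(2)^n/n!$ lies in $L_{2n}$. For a monomial $\mu$ in $\delta,\sigma$ of weight $2n$, we have $\langle\mu\cdot1,\varpi_n\rangle\neq0$ if and only if $\mu=\delta^n$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For a monomial $\mu$, put $e_\mu=\mu(A,B)\cdot1\in W$. This series has coefficients in $\Z_3$. By \eqref{eq:AB}, it is congruent modulo $3$ to $\mu\cdot1$ plus terms of higher weight.

Let $W_{<w}$ be the space of truncations of elements of $W$ to weights less than $w$. By Lemma~\ref{lem:W}, its dimension is at most $\sum_{i<w}d_i$. This is the number of monomials $\nu$ of weight less than $w$. The truncations of the corresponding $e_\nu$ are independent modulo $3$ by Proposition~\ref{prop:free}. They therefore form a $\Z_3$-basis of the module of integral elements of $W_{<w}$.

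Let $\mu$ have weight $w$. The truncation of $e_\mu$ is divisible by $3$. Hence there are $a_\nu\in\Z_3$ such that
\[
\tilde e_\mu=e_\mu-3\sum_\nu a_\nu e_\nu
\]
has no terms of weight less than $w$. Its part $Z_\mu$ of weight $w$ lies in $M_w$ by Lemma~\ref{lem:W}. It reduces to $\mu\cdot1$. There are $d_w$ such monomials, so the $Z_\mu$ form a basis of $M_w$ by Proposition~\ref{prop:free}.

(ii) Consider the function on the Galois group
\[
\beta(g')=\prod_{l=0}^{n-1}\frac{\chi(g')^2-16^l}{16^n-16^l}.
\]
By (G1), it is a polynomial of degree $n$ in $\langle\Phi_{g'},yx\rangle$. Its leading coefficient is a $3$-adic unit times $1/n!$, since $v_3(16^n-16^l)=1+v_3(n-l)$. On $F$, the product of the coefficients of two words is the coefficient of their shuffle product plus a combination of coefficients of shorter words \cite{CFL}. Thus $\beta$ extends to a linear form on $W$ which involves only words of weight at most $2n$, and whose part of weight $2n$ is a unit times $(yx)^{\sh n}/n!$. In particular, $\beta(\tilde e_\mu)$ is a unit times $\langle Z_\mu,\varpi_n\rangle$ for $\mu$ of weight $2n$.

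Since $\beta$ factors through $\chi$ and $\chi(h)=1$, we have $\beta(e_\nu)=0$ whenever $\nu$ contains $\sigma$. Moreover, $\beta(g^i)=0$ for $0\leq i<n$, and $\beta(g^n)=1$. Hence $\beta(e_{\delta^i})=0$ for $i<n$, and $\beta(e_{\delta^n})=1$. It follows that $\langle Z_\mu,\varpi_n\rangle$ is a unit for $\mu=\delta^n$ and is zero otherwise. So $\varpi_n$ is integral on $M_{2n}$, that is, it lies in $L_{2n}$.
\end{proof}

\subsection{Proof of Main Theorem A}

By \eqref{eq:reg} and Lemma~\ref{lem:bijection}, the elements in the theorem are, up to sign, the products $\varpi_n\zm(\pi(\bw))$ of weight $w$ with $\bw$ regular. The same lemma gives the bound on the number of boxes. The products lie in $L_w$ by Proposition~\ref{prop:lattice}(ii). By Nakayama's lemma, it suffices to show that they form a basis of $L_w/3L_w$.

By \eqref{eq:lazard} and Proposition~\ref{prop:lattice}(i), the dual space is the part of weight $w$ of $\bigoplus_iU'\delta^i\cdot1$. Multiplication of motivic multiple zeta values is dual to the coproduct of $U$, and $\varpi_n$ vanishes on all monomials other than $\delta^n$. Every monomial occurring in an element of $U'$ of positive weight contains $\sigma$. Hence, for $u\in U'$,
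\[
\langle u\delta^i\cdot1,\ \varpi_n\zm(\pi(\bw))\rangle=
\begin{cases}0&\text{if }i<n,\\ \pm\langle u\cdot1,\pi(\bw)\rangle&\text{if }i=n,\end{cases}
\]
with a sign depending only on $n$. The pairing is therefore block triangular. Its diagonal blocks are invertible by Corollary~\ref{cor:perfect}. This proves Main Theorem~\ref{thmA:basis}.\qed

\section{Polynomial generators}\label{sec:generators}

In this section we prove Main Theorem~\ref{thmA:generators}. On Lie elements we may reverse the order of the entries, and this turns the words $\pi(\bw)$ into convergent ones.

Let $\cL_1$ be the set of sequences which begin with $\sigma_5$ or $\sigma_7$ and are strictly larger than all their nontrivial rotations for the order \eqref{eq:order}. Let $\cL_2$ be the set of sequences in $\sigma_3,\gamma$ which begin with $\sigma_3$ and are strictly smaller than all their nontrivial rotations. Every aperiodic necklace other than $(\gamma)$ has exactly one representative in $\cL_1\cup\cL_2$.

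\begin{definition}\label{def:generators}
For $\bw\in\cL_1$, put $\pi'(\bw)=\pi(\bw)$. For $\bw\in\cL_2$, let $\pi'(\bw)$ be the result of the following history. The letters before the first $\gamma$ act by pushes, the first $\gamma$ acts by the split $(q,p)$, and every later letter acts by its split with $\ell=p$. If $\pi'(\bw)=(t^{k_1-1},\ldots,t^{k_r-1};m)$, we attach to $\bw$ the index
\[
\bk(\bw)=(\{1\}^m,k_r,\ldots,k_1).
\]
We put $\cG=\{\bk(\bw)\mid\bw\in\cL_1\cup\cL_2\}$.
\end{definition}

Here $k_1\geq3$, so the series $\zeta(\bk(\bw))$ converges. As in Lemma~\ref{lem:bijection}, the depth of $\bk(\bw)$ is at most a third of its weight. For example, $(\sigma_5,\gamma)$ gives $(1,2,8)$, and $(\sigma_3,\gamma,\gamma)$ gives $(1,1,4,3,6)$.

Let $\fl\subset U'$ be the free Lie algebra generated by the $(\ad\delta)^i\sigma$. It is spanned by the Lie monomials in $\sigma_3,\gamma,\sigma_5,\sigma_7$ other than $\gamma$.

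\begin{lemma}\label{lem:lie}
For every nonzero $u\in\fl$ there is $\bw\in\cL_1\cup\cL_2$ such that the word of $\bk(\bw)$ has nonzero coefficient in $u\cdot1$.
\end{lemma}
\begin{proof}
Put $Z=u^\sharp\in\fl$. By \eqref{eq:local}, each of the four barred operators is the sum of a derivation of $T(R)$ preserving Lie elements and the right multiplication by a Lie element. Such operators are closed under commutators. Thus $\bar Z\cdot1$ is a Lie element of $T(R)$, and reversing the entries of a word changes its coefficient only by a sign. By Lemma~\ref{lem:compare}, it suffices to find $\bw$ occurring in $Z$ with $\bw\in\cL_1\cup\cL_2$ and $\langle\bar Z\cdot1,\pi'(\bw)\rangle\neq0$.

The smallest word of a nonzero homogeneous Lie polynomial is smaller than its nontrivial rotations, and the largest word is larger than them \cite[Chapter~5]{Re}. This applies to $Z$ and to its multihomogeneous components. If $Z$ involves $\sigma_5$ or $\sigma_7$, its largest sequence $\bw$ therefore lies in $\cL_1$, and we conclude by Theorem~\ref{thm:triangular}.

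Otherwise the smallest sequence $\bw$ of $Z$ lies in $\cL_2$. Consider a history with result $\pi'(\bw)$ of a sequence $\bw'$ in $\sigma_3,\gamma$. By Lemma~\ref{lem:kinds} and \eqref{eq:splits}, it agrees with the history in Definition~\ref{def:generators} up to and including the first $\gamma$. Suppose that the two agree before a later step $i$. This step is then a split with $\ell=p$ in both, so equal letters make equal moves. If $w_i=\sigma_3$, the entry created at step $i$ ends as $p$ or $p^2$, which forces $w'_i=\sigma_3$. Hence $\bw'\leq\bw$, and the history is unique for $\bw'=\bw$. Since $\bw$ is the smallest sequence of $Z$, it is the only one that contributes.
\end{proof}

In characteristic $3$ a primitive element need not be a Lie polynomial. We recall the standard description (see \cite{Ja}). If $\mathfrak a$ is a free Lie algebra, the primitive elements of its enveloping algebra form the union of the spaces $\mathfrak a^{(i)}$ spanned by the $a^{3^j}$ with $a\in\mathfrak a$ and $j\leq i$. Commutators of primitive elements lie in $\mathfrak a$. For $i\geq1$, the map $a\mapsto a^{3^i}$ induces a bijection $\mathfrak a\to\mathfrak a^{(i)}/\mathfrak a^{(i-1)}$. Let $\ff$ be the free Lie algebra on $x,y$ over $\F_3$.

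\begin{lemma}\label{lem:restricted}
If $u\in U'$ is primitive and $u\cdot1\in\ff$, then $u\in\fl$.
\end{lemma}
\begin{proof}
Consider the operators $v\mapsto D(v)+v\psi$, where $\psi$ is primitive and $D$ is a derivation with $D(x),D(y)\in[\ff,\ff]$. Such a $D$ maps all primitive elements into $[\ff,\ff]$. The operators of this form with $\psi\in[\ff,\ff]$ include $\sigma$, and they are closed under commutators and under $\ad\delta$. Hence they include the action of $\fl$, and $\fl\cdot1\subset\ff$.

The cube of the operator given by $(D,\psi)$ is given by
\[
\bigl(D^3,\ \psi^3+D^2(\psi)+[\psi,D(\psi)]\bigr).
\]
By induction, $a^{3^i}\cdot1\equiv(a\cdot1)^{3^i}\pmod{\ff^{(i-1)}}$ for $a\in\fl$ and $i\geq1$. If $u\notin\fl$, then $u\equiv a^{3^i}\pmod{\fl^{(i-1)}}$ for some $i\geq1$ and $a\neq0$. Since $a\cdot1\neq0$ by Proposition~\ref{prop:free}, we get $u\cdot1\notin\ff^{(i-1)}$. This contradicts $u\cdot1\in\ff$.
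\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thmA:generators}]
By Theorem~\ref{thm:brown}, $\cH$ is a polynomial algebra. Its number of generators in weight $w\geq3$ is the dimension of $\fl$ in weight $w$. This is also the number of elements of $\cL_1\cup\cL_2$ of weight $w$. It suffices to show that the corresponding $\zm(\bk(\bw))$ span $\cH_w$ modulo products.

Otherwise there is $Z\in M_w$, nonzero modulo $3$, which annihilates them and all products. Then $Z$ is a Lie polynomial over $\Q_3$ with integral coefficients, so its reduction lies in $\ff$. By Proposition~\ref{prop:lattice}(i), this reduction is $u\cdot1$ for some nonzero $u\in U$, and $u$ is primitive by Proposition~\ref{prop:free}. Write $u=u_0+c\delta^n$ as in Lemma~\ref{lem:primitive}. If $w=2n$, then $Z$ annihilates the product $\varpi_n$, so $c=0$ by Proposition~\ref{prop:lattice}(ii). Thus $u\in U'$ in all cases, and $u\in\fl$ by Lemma~\ref{lem:restricted}. This contradicts Lemma~\ref{lem:lie}.
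\end{proof}

\section{Applications}\label{sec:applications}

In this section we show that the depth of our basis is minimal, and apply the basis to cyclic Schur multiple zeta values.

\subsection{Minimality of the depth}

\begin{corollary}\label{cor:depth}
For $w\geq2$, the space $\cH_w$ is spanned by motivic multiple zeta values of depth at most $\lfloor(w+1)/3\rfloor$. It is not spanned by those of smaller depth.
\end{corollary}
\begin{proof}
For $n\geq1$, $\zm(2)^n$ is a rational multiple of $\zm(2n)$ \cite{Br1}. Depth is additive under the shuffle product. Hence the basis elements of Main Theorem~\ref{thmA:basis} have depth at most $w/3$ for $n=0$, and at most $1+(w-2n)/3$ for $n\geq1$.

Conversely, write $w=3r+2i$ with $i\in\{0,1,2\}$. In the notation of the proof of Proposition~\ref{prop:lattice}, the series $B^r\tilde e_{\delta^i}$ has no terms of weight less than $w$. Its part of weight $w$ is $S_{\psi_h}^r(Z_{\delta^i})$, where $S$ is now taken over $\Z_3$. This element lies in $M_w$, and it is nonzero because it reduces to $\sigma^r\delta^i\cdot1$. The operator $S_{\psi_h}$ raises the depth by at least $1$. For $i>0$, the element $Z_{\delta^i}$ has depth at least $1$, since $\zm(x^{2i})=0$. We have thus found a nonzero linear form on $\cH_w\otimes\Q_3$ which vanishes in depths less than $\lfloor(w+1)/3\rfloor$.
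\end{proof}

\subsection{Cyclic Schur multiple zeta values}

\begin{corollary}\label{cor:cyclic}
Every cyclic Schur multiple zeta value with an admissible diagonally constant index of weight $w$, in the sense of \cite{FLY}, is a $\Z_{(3)}$-linear combination of the numbers
\[
\frac{\pi^{2n}}{3^n\,n!}\,\zeta(\bk;m(\bk))\qquad(n\geq0,\ \bk\in\cB,\ 2n+\wt(\bk)+m(\bk)=w).
\]
For its motivic version the expansion is unique.
\end{corollary}
\begin{proof}
By the integral--series identity of \cite{FLY}, the value is the integral of an admissible $2$-labeled poset with $w$ elements. This integral is a sum of multiple zeta values of weight $w$, one for each linear extension \cite[Corollary~2.4]{Ya}. The motivic version is the corresponding element of $L_w$. We apply Main Theorem~\ref{thmA:basis} and use $\zeta(2)=\pi^2/6$.
\end{proof}

\end{document}
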